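\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dist}{\mathbf{d}}
\newcommand{\pt}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\GL}{\mathrm{GL}^+_2(\R)}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsl}{\mathfrak{sl}_2}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Rq}{\mathsf{R}}
\newcommand{\Yc}{\mathsf{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

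\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Carath\'eodory $\ne$ Kobayashi]{Carath\'eodory's Metric and Period Coordinates on Manifolds of Finite Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complete hyperbolic complex manifold of dimension at least two which has a quotient of finite volume. Suppose that the dual of its Kobayashi metric is smooth and strongly convex near a single covector. We prove that the Carath\'eodory and Kobayashi metrics agree on $X$ only when $X$ is the ball. Markovi\'c's theorem that they differ on Teichm\"uller space is a special case. The proof goes through a dichotomy: if the nearby covectors are dual to complex geodesics, then either $X$ is the ball, or an open part of $T^*X$ has period coordinates, like the principal stratum of quadratic differentials.
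\end{abstract}

\maketitle

\section{Introduction}

The Carath\'eodory pseudometric $\dist_C$ and the Kobayashi pseudometric $\dist_K$ of a complex manifold $X$ satisfy $\dist_C\le\dist_K$. Lempert \cite{Lempert} proved that equality holds on convex domains, and these include the bounded symmetric domains. Teichm\"uller spaces resemble symmetric domains in two ways: they have quotients of finite volume, and any two of their points lie on a complex geodesic. Nevertheless, Markovi\'c \cite{Markovic} showed that $\dist_C\ne\dist_K$ on the Teichm\"uller space of a closed surface of genus at least two. This was extended to all finite dimensional Teichm\"uller spaces of dimension at least two in \cite{G-M}, and to all but seven of the infinite dimensional ones by Lin and Markovi\'c \cite{L-M}. It is also known for most strata with an unmarked zero of odd order that the generic Teichm\"uller disc is not a holomorphic retract \cite{AANZ}.

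These proofs depend on computations with particular degenerating flat surfaces. In this paper we show that in finite dimensions the phenomenon is a general one, and has a proof in which Riemann surfaces play no part.

Throughout, $X$ is a connected complex manifold of dimension $n\ge2$ on which $\dist_K$ is a complete metric. By $\|v\|_C\le\|v\|_K$ we denote the infinitesimal Carath\'eodory and Kobayashi metrics. The \textsl{Kobayashi cometric} is the continuous function on $T^*X$ given by
$$
H(\xi)=\max\{|\xi(v)|:\ \|v\|_K\le 1\}.
$$
We say that $X$ has a \textsl{quotient of finite volume} if $\{H\le1\}/\Gamma$ has finite symplectic volume for some discrete group $\Gamma<\Aut(X)$. This holds in particular when $X/\Gamma$ is compact.

\begin{definition}
A covector $\xi\ne0$ is regular if $H$ is $C^\infty$ on a neighbourhood of $\xi$ in $T^*X$, and the real Hessian of $H^2$ along the fibre is positive definite at $\xi$. By $v_\xi$ we denote the dual vector, that is, the unique vector with $\|v_\xi\|_K=1$ and $\xi(v_\xi)=H(\xi)$.
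\end{definition}

\begin{theorem}\label{thm-main}
Suppose that $X$ has a quotient of finite volume, and at least one regular covector. Then $\dist_C\ne\dist_K$ on $X$, unless $X$ is biholomorphic to the ball. More precisely, if $X$ is not the ball then $\|v_\xi\|_C<\|v_\xi\|_K$ for an open and dense set of regular covectors $\xi$.
\end{theorem}

On a finite dimensional Teichm\"uller space, $H$ is the $L^1$ norm of a quadratic differential \cite{Royden}. Every $\varphi$ in the principal stratum is regular: $H$ is real analytic there, and its Hessian in the direction $\psi$ is $\int|\varphi|\,(\Img\psi/\varphi)^2$. The volume is finite by \cite{Masur}, \cite{Veech}, and in dimension at least two the automorphism group is discrete. So Theorem \ref{thm-main} recovers $\dist_C\ne\dist_K$ on all these spaces.

\begin{remark}
The closest earlier rigidity theorems assume either a convex realisation or a Hermitian metric. A bounded convex domain is symmetric if it has a compact quotient (Frankel \cite{Frankel}), or a quotient of finite volume (Kuai, Liu and Wu \cite{KLW}). Stanton \cite{Stanton} showed that $X$ is the ball if the two infinitesimal metrics agree and are smooth and Hermitian. In Theorem \ref{thm-main} the manifold need not be a domain, and the two metrics are compared near one direction only.
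\end{remark}

It is natural to expect that if $X$ has a quotient of finite volume and $\dist_C=\dist_K$, then $X$ is a bounded symmetric domain. Theorem \ref{thm-main} proves this in the presence of a regular covector. We do not treat the remaining case, which contains the symmetric domains of higher rank.

\subsection{Period coordinates}
Following \cite{L-M}, a \textsl{holo-isometric disc} is a holomorphic map $\D\to X$ which is an isometry for the Kobayashi metrics. Theorem \ref{thm-main} is derived from a description of the manifolds that have many such discs. Let $\pi:T^*X\to X$ be the projection, $\alpha=\sum\xi_j\,dz_j$ the tautological one form, and $\la\cdot,\cdot\ra$ the standard symplectic form on $\R^{2n}$, extended bilinearly to $\C^{2n}$.

\begin{definition}
An open set $U\subset T^*X$ has period coordinates if it carries an action of $\GL$, whose orbits project onto holo-isometric discs, and an atlas of holomorphic charts $\omega=x+iy\in\C^{2n}$ such that
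\begin{enumerate}
\item the transition maps belong to $\Sp(2n,\R)$,
\item $H=\la x,y\ra$ and $\alpha=\frac12\la\omega,d\omega\ra$,
\item $\GL$ acts linearly on the pair $(x,y)$.
\end{enumerate}
\end{definition}

The model is the principal stratum, where $\omega$ is given by the periods of $\sqrt\varphi$. The following theorem says that, apart from the ball, this structure is forced. The Carath\'eodory metric does not appear in it.

\begin{theorem}\label{thm-dich}
Suppose that $X$ has a quotient of finite volume. Let $U_0$ be a non-empty open set of regular covectors whose dual vectors are tangent to holo-isometric discs. Then either $X$ is biholomorphic to the ball, or $U_0$ is contained in an open set which has period coordinates.
\end{theorem}

In the second case we also show that the associated symplectic cocycle has no zero Lyapunov exponents (Proposition \ref{prop-lyap}). This is an abstract counterpart of Forni's theorem \cite{Forni}.

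\subsection{Outline}
We first lift the discs to $T^*X$, as Lempert does for convex domains (see also \cite{A-P}). The lifts sweep out an open set $U$ on which $H$ is smooth. We show that $H$ is the potential of a hypersymplectic structure on $U$, in the sense of Hitchin \cite{Hitchin}, and that $\SL$ acts by isometries. Two tensors govern this structure: the curvature, which is a quartic form $\Rq$, and the second fundamental form of the fibres of $\pi$, which is a cubic form $\Yc$. The proof consists of three implications:
\begin{itemize}
\item if $\Rq\not\equiv0$ then $\Yc\equiv0$,
\item if $\Yc\equiv0$ then $X$ is the ball,
\item if $\Rq\equiv0$, and the discs are holomorphic retracts, then $\Yc\equiv0$.
\end{itemize}
Since $\Rq\equiv 0$ gives period coordinates, the first two prove Theorem \ref{thm-dich}.

Finiteness of the volume makes $\Rq$ parallel. This produces a simple Lie algebra, and the first implication becomes algebraic. When $\Yc\equiv0$ we obtain a local period map from $X$ to a bounded symmetric domain, and a formula for $H$ on a small open set. Recurrence shows that any analytic continuation of such a formula continues to compute $H$. A degree count then shows that the domain has rank one.

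For the third implication we average the retractions over an amenable group, an idea taken from \cite{Markovic} and \cite{L-M}. The averaged retractions turn out to be the values, at real parameters $b$, of a locally defined generating function $f(z,b)$. Therefore $f$ extends over all of $X$, and its Hessian in $b$ maps $X$ into the Siegel space. The Schwarz lemma for this map is an equality to second order. So its third order term vanishes, and this term contains $\Yc$.

\subsection{Organization}
In Section \ref{sec-lift} and Section \ref{sec-hyp} we construct $U$ and describe its geometry. Section \ref{sec-rec} collects the consequences of recurrence. The first implication is proved in Section \ref{sec-lie}, and the second in Section \ref{sec-ball}, where we complete the proof of Theorem \ref{thm-dich}. The last three sections prove Theorem \ref{thm-main}.

\section{Holo-isometric discs and their lifts}\label{sec-lift}

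We use the metric $|d\zeta|/(1-|\zeta|^2)$ on $\D$, and $|dw|/(2\Img w)$ on the upper half plane $\Ha$. Since $\dist_K$ is complete, $X$ is taut. Recall that $\dist_K$ is the length metric of the convex Finsler norm dual to $H$ (see \cite{Kobayashi} for these facts). We often use the following remark. If $\xi$ is regular and $H(\xi)=1$, then $\xi$ is the only covector with $H\le1$ which takes the value $1$ on $v_\xi$.

Let $Z$ be the Hamiltonian vector field of $H$ with respect to $\Real d\alpha$, and $g_t$ its flow. In holomorphic coordinates, $Z$ is given by
\begin{equation}\label{eq-ham}
\dot z=2\pt_\xi H,\qquad \dot\xi=-2\pt_zH.
\end{equation}
The flow is defined locally wherever $H$ is smooth, and it preserves $\Real\alpha$.

\subsection{Propagation of smoothness}

\begin{lemma}\label{lemma-prop}
Let $S\subset\R^m$ be open, and let $M,M'$ be complex manifolds with $M$ connected. Suppose that $g:S\times M\to M'$ is continuous, and holomorphic in the second variable. If $g$ is smooth (respectively, real analytic) near one point of $\{s_0\}\times M$, then it is so near every point of $\{s_0\}\times M$.
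\end{lemma}
\begin{proof}
We need to show that the open set of good points in $M$ is closed. So we may assume that $M$ is a ball, that $g$ is a bounded function, and that $g$ is smooth (analytic) near $Q\times M_0$, where $Q$ is a closed cube centred at $s_0$ and $M_0\subset M$ is a small closed ball. Expand $g(s,z)=\sum c_k(z)T_k(s)$ in Chebyshev polynomials on $Q$. The coefficients $c_k$ are holomorphic and uniformly bounded. On $M_0$ they decay faster than every power of $|k|$ (respectively, exponentially). By the three circles theorem, the same type of decay holds on every compact subset of $M$. The lemma follows.
\end{proof}

\subsection{The set $U$}
Let $U_0$ be as in Theorem \ref{thm-dich}. After enlarging it, we assume that $U_0$ is invariant under $\Gamma$ and under multiplication by $\C^*$.

\begin{proposition}\label{prop-U}
The set $U_0$ is contained in an open set $U$, invariant under $\C^*\times\Gamma$, on which $H$ is smooth and positive, and which has the following properties.
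\begin{enumerate}
\item For each $\xi\in U$ with $H(\xi)=1$ there is a holomorphic map $\wt\phi_\xi:\D\to U$ such that
\begin{equation}\label{eq-lift}
g_t(e^{-i\theta}\xi)=e^{-i\theta}\cosh^2(t)\,\wt\phi_\xi(e^{i\theta}\tanh t).
\end{equation}
The map $\phi_\xi=\pi\circ\wt\phi_\xi$ is a reparametrisation of one of the given discs. The family of these lifts is preserved by $\wt\phi\mapsto(\wt\phi\circ m)/m'$, for $m\in\Aut(\D)$.
\item The maps $\Pi_\zeta(\xi)=H(\xi)\,\wt\phi_{\xi/H(\xi)}(\zeta)$ are local diffeomorphisms, and
\begin{equation}\label{eq-quad}
\Pi_\zeta^*\alpha=\alpha+\zeta(\bar\pt H-\pt H)-\zeta^2\bar\alpha .
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\xi\in U_0$ be a unit covector at $p$, and $\phi=\phi_\xi$ a holo-isometric disc with $\phi'(0)=v_\xi$. For small $\zeta$, let $\wt\phi(\zeta)$ be the regular covector dual to $\phi'(\zeta)$, normalised by $\wt\phi(\phi')=1$. The images of the radii minimise length, so (\ref{eq-lift}) holds for small $t$. Differentiating it at $t=0$ gives
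$$
\pt\wt\phi(0)+e^{-2i\theta}\,\bar\pt\wt\phi(0)=-2\pt_zH(\xi)
$$
for the fibre components, and for all $\theta$. Hence $\bar\pt\wt\phi(0)=0$. The same applies at nearby points, so $\wt\phi$ is holomorphic near $0$. The computation also shows that, for a holomorphic lift, if one lifted radius satisfies (\ref{eq-ham}) at the centre then they all do.

By (\ref{eq-lift}), the disc $\phi_\xi$ is determined by $\xi$, and depends smoothly on $\xi$ for small $\zeta$. By tautness it depends continuously on $\xi$ on all of $\D$. So by Lemma \ref{lemma-prop} it depends smoothly on $\xi$ on all of $\D$.

For small $\zeta$ set $\alpha_\zeta=\Pi_\zeta^*\alpha$. This form is holomorphic in $\zeta$. Since $g_t$ preserves $\Real\alpha$, from (\ref{eq-lift}) we get
\begin{equation}\label{eq-real}
\Real(\bar\zeta\alpha_\zeta)=(1-|\zeta|^2)\Real(\bar\zeta\alpha).
\end{equation}
Comparing Taylor coefficients yields $\alpha_\zeta=\alpha+\zeta\alpha_1-\zeta^2\bar\alpha$. Here $\alpha_1$ is the Lie derivative of $\alpha$ along $Z$, which equals $dH-2\pt H$. This is (\ref{eq-quad}) for small $\zeta$. We define $\alpha_\zeta$ by this polynomial for all $\zeta\in\D$.

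Next we extend $\wt\phi$. For $u\in T_\xi U_0$, let $I_u$ be the derivative of $\phi_{\xi/H(\xi)}$ in the direction $u$. It is a holomorphic section of $\phi^*TX$, with $I_u(0)=d\pi(u)$. Near $0$ we have
\begin{equation}\label{eq-jac}
\wt\phi(I_u)=\alpha_\zeta(u),\qquad \wt\phi(\phi')=1.
\end{equation}
So $\wt\phi$ extends meromorphically to $\D$, and (\ref{eq-jac}) persists. For $\zeta=e^{i\theta}\tanh t$, consider the map $(\xi',t')\mapsto\phi_{\xi'}(e^{i\theta}\tanh t')$, where $\xi'$ is a unit covector at $p$. Its Jacobian at $(\xi,t)$ is real analytic in $\zeta\ne0$, and is non-zero for small $\zeta$. Thus it is non-zero for a dense set of $\zeta$. For such $\zeta$ the function $\dist_K(p,\cdot)=t'$ is smooth near $\phi(\zeta)$. By (\ref{eq-real}) and (\ref{eq-jac}), its differential is the real part of $e^{-i\theta}\wt\phi(\zeta)/(1-|\zeta|^2)$. The differential of a distance function has norm one, so
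$$
H(\wt\phi(\zeta))=1-|\zeta|^2 .
$$
Hence $\wt\phi_\xi$ has no poles. It depends continuously on $\xi$ by Vitali's theorem, and smoothly by Lemma \ref{lemma-prop}.

Now $\Pi_\zeta$ is defined on $U_0$ for every $\zeta\in\D$, and by (\ref{eq-real}) it is a local diffeomorphism. Let $U$ be the union of the sets $\C^*\cdot\Pi_\zeta(U_0)$. Since $H\circ\Pi_\zeta=(1-|\zeta|^2)H$, the function $H$ is smooth on $U$. The maps $\cosh^2(t)\,\Pi_{\tanh t}$ preserve $\Real\alpha$, and $\Real\alpha$ takes the value $H$ on their velocity. So this velocity is $Z$. Consequently, each lift $(\wt\phi\circ m)/m'$ satisfies (\ref{eq-ham}) at the centre along one radius, and hence along all of them. This proves (1). The argument above now gives (2) on all of $U$.
\end{proof}

From now on we replace $U$ by one of its components, and $\Gamma$ by the stabiliser of that component. We let $U_1=U\cap\{H=1\}$. Scaling and reparametrisation define an action of $\R_+\times\Aut(\D)$ on $U$ which commutes with $\Gamma$.

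\section{The hypersymplectic structure}\label{sec-hyp}

\subsection{The bundle $W$}
We regard $TU$ as a complex vector bundle. It carries the complex symplectic form $\la u,u'\ra=d\alpha(u,u')$, and the Levi form $h(u,u')=\sum H_{j\bar k}\,u_j\overline{u'_k}$. Define an antilinear map $\sigma$ by
$$
h(u,u')=\tfrac i2\la u,\sigma u'\ra .
$$

\begin{lemma}\label{lemma-sigma}
We have $\sigma^2=1$, and $\la\sigma u,\sigma u'\ra=\overline{\la u,u'\ra}$.
\end{lemma}
\begin{proof}
By (\ref{eq-quad}), $\Pi_\zeta^*d\alpha=d\alpha+2\zeta\,\pt\bar\pt H-\zeta^2d\bar\alpha$. The value of this form on the vectors $(u,s)$ and $(u',s')$ of $TU\otimes_\R\C=TU\oplus\overline{TU}$ is
$$
\la u+i\zeta\sigma s,\ u'+i\zeta\sigma s'\ra+\zeta^2\big(\la\sigma s,\sigma s'\ra-\overline{\la s,s'\ra}\big).
$$
The form has rank $2n$, like $d\alpha$. So the second term vanishes. Since $h$ is Hermitian, it follows that $\la u,\sigma u'\ra=\la\sigma^2u,\sigma u'\ra$.
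\end{proof}

Let $W$ be the fixed subbundle of $\sigma$. It is a real symplectic bundle of rank $2n$, and $TU=W_\C=\R^2\otimes W$. We write $\bar u$ for $\sigma u$.

The endomorphisms $i$, $\sigma$, $i\sigma$ are skew for the pseudo-Riemannian metric $\Real h$. The corresponding two forms are multiples of $i\pt\bar\pt H$, $\Img d\alpha$ and $\Real d\alpha$, so they are closed. Such a structure is called hypersymplectic. We use two standard facts about it (see \cite{Hitchin}, \cite{DJS}). First, the three endomorphisms are parallel for the Levi-Civita connection $\nabla$. Thus $\nabla$ comes from a symplectic connection on $W$. Second, for $a,b,a',b'\in W$ the curvature is given by
\begin{equation}\label{eq-curv}
R(a+ib,a'+ib')=\Rq(a,b')-\Rq(a',b)\in\fsp(W),
\end{equation}
where $\la\Rq(a,b)c,d\ra$ is a symmetric quartic form on $W$. We denote this form by $\Rq$ as well.

Let $\omega=2\sum\xi_j\pt_{\xi_j}$, and write $\omega=x+iy$ with $x,y$ sections of $W$. From the homogeneity of $\alpha$ and $H$ we get $\pt H=h(\cdot,\omega)$, and then
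\begin{equation}\label{eq-omega}
\nabla_u\omega=u,\qquad \alpha(u)=\tfrac12\la\omega,u\ra,\qquad H=\la x,y\ra,\qquad Z=i\bar\omega .
\end{equation}
Let $V\subset W$ be the symplectic complement of $x$ and $y$. Since $\nabla$ has no torsion, the first identity gives $R(\cdot,\cdot)\omega=0$. So $\Rq$ is a quartic form on $V$.

\subsection{The action of $\GL$}
By (\ref{eq-omega}), the action of $\R_+\times\Aut(\D)$ is generated by the vector fields $A\omega$, where $A$ is a real $2\times2$ matrix acting on the first factor of $\R^2\otimes W$. We view it as an action of $\GL$, in which $-1$ acts trivially. The bundles $W$ and $V$ are flat along the orbits. Let $g_*:W_\xi\to W_{g\xi}$ denote parallel transport along a path from $1$ to $g$ in $\GL$. Since $\nabla(A\omega)=A$, we have
\begin{equation}\label{eq-dg}
dg=g\otimes g_*\quad\text{on }\R^2\otimes W.
\end{equation}
In particular, $\GL$ preserves $\nabla$, and $\SL$ acts by isometries. Thus $\SL$ preserves the Liouville measure on $U_1/\Gamma$, which is finite by assumption.

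For $w\in\Ha$ we set
$$
\xi_w=\begin{pmatrix}1&\Real w\\0&\Img w\end{pmatrix}\xi,\qquad
m_w\xi=\frac{\xi_w}{\Img w},\qquad
a_t=m_{ie^{2t}}=\begin{pmatrix}e^{-t}&0\\0&e^{t}\end{pmatrix}.
$$
The value of $\omega$ at $\xi_w$ is the parallel transport of $x+wy$. The map $w\mapsto\pi(\xi_w)$ is the disc $\phi_\xi$, parametrised by $\Ha$. The elements $m_w$ form a solvable subgroup $\Aff<\SL$.

\subsection{The Hodge structure}
Let $W^{1,0}=\ker d\pi$. This is a holomorphic Lagrangian subbundle of $W_\C$ containing $\omega$. We let $V^{1,0}=W^{1,0}\cap V_\C$. For sections $s,t$ of $W^{1,0}$, and $u\in TU$, set
$$
\beta(u;s,t)=\la\nabla_us,t\ra .
$$
This tensor is complex linear in $u$, and symmetric in $s,t$. Moreover, $\beta(u;\omega,t)=\la u,t\ra$.

\begin{definition}
The cubic form $\Yc$ is the restriction of $\beta$ to $u\in W^{1,0}$.
\end{definition}

Since $W^{1,0}$ is integrable, $\Yc$ is symmetric. It vanishes if one argument is $\omega$, so it is a cubic form on $V^{1,0}$.

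Along each disc, $V^{1,0}$ is a holomorphic family of Lagrangian subspaces in the flat bundle $V_\C$. We call it the \textsl{period curve} of the disc. Recall that the Lagrangian subspaces on which $h$ is positive form the Siegel space of $V$.

\begin{lemma}\label{lemma-B}
Every $\xi\in U$ is regular. Every period curve lies in the Siegel space, and its derivative has norm less than one at every point, with respect to the Kobayashi metrics.
\end{lemma}
\begin{proof}
Let $s,t$ be constant vertical vector fields. The one form $\la s,\cdot\ra$ is closed, so $\la\nabla_ts,\bar\omega\ra=\beta(\bar\omega;s,t)$. Differentiating $\pt H(s)=h(s,\omega)$, we find that the second order term of $H(\xi+s)$ is
$$
h(s,s)+\Real B(s,s),\qquad\text{where } B=\tfrac12\beta(Z;\cdot,\cdot).
$$
Also $B(\omega,t)=-h(t,\omega)$. Thus $\xi$ is regular if and only if $|B(s,s)|<h(s,s)$ for every non-zero $s\in V^{1,0}$.

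By convexity of $H$, we have $h\ge0$ on $V^{1,0}$. Each orbit contains a regular covector. So by the maximum principle the period curve lies in the open Siegel space. In the bounded model centred at a given point, the curve is the graph of a map $T:V^{1,0}\to\overline{V^{1,0}}$, and the derivative along $Z$ satisfies $\la\dot Ts,t\ra=2B(s,t)$. So the norm of the derivative is the norm $\|B\|$ of $B$ on $(V^{1,0},h)$. By the Schwarz lemma $\|B\|\le1$. If equality holds at one point, then a matrix coefficient of $T$ is an automorphism of the disc, and equality holds along the whole disc. This is excluded by the regular covector.
\end{proof}

Let $J$ be the complex structure on $W$ whose $i$-eigenspace is $W^{1,0}$. The \textsl{Hodge norm} on $W$ is defined by $\|s+\bar s\|^2=h(s,s)$, for $s\in W^{1,0}$.

\section{Recurrence}\label{sec-rec}

The Hodge norms at the points $0$ and $T$ of the bounded model differ at most by the factor $\sqrt{(1+\|T\|)/(1-\|T\|)}$. So, as in \cite{Forni}, for $e\in V$ we have
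$$
\Big|\frac{d}{dt}\log\|(a_t)_*e\|\Big|\le\|B\|<1 .
$$
We call $\xi\in U_1$ \textsl{generic} if it is forward recurrent for $a_t$ modulo $\Gamma$, if it satisfies the conclusion of the Oseledets theorem, and if its Lyapunov exponents on $V$ lie in $(-1,1)$. By the above inequality and the ergodic theorem, almost every $\xi$ is generic. From (\ref{eq-dg}) we get that for generic $\xi$
\begin{equation}\label{eq-contract}
\|da_t(e)\|=e^{-t}\|(a_t)_*e\|\to0\quad\text{as $t\to+\infty$, for all } e\in V_\xi\oplus\R y .
\end{equation}

\begin{lemma}\label{lemma-complete}
For almost every $\xi\in U$, and every $e\in V_\xi$, the $\nabla$-geodesics with the initial velocities $e$ and $ie$ exist in $U$ for all time.
\end{lemma}
\begin{proof}
Let $\xi$ be generic, and $\gamma_ka_{t_k}\xi\to\xi$, with $\gamma_k\in\Gamma$ and $t_k\to+\infty$. By (\ref{eq-contract}), the exponential map is defined on $d(\gamma_ka_{t_k})(e)$ for large $k$. Since $\gamma_ka_{t_k}$ preserves $\nabla$, the exponential map is defined on $e$. The rest follows by scaling and rotating $\xi$.
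\end{proof}

Let $\nabla^V$ be the connection on $V$ obtained by projecting $\nabla$. Fix a symplectic vector space $V_0$ of dimension $2n-2$. The next lemma follows a familiar scheme from the rigidity theory of group actions, in which an invariant tensor is killed by the dynamics (compare \cite{Kanai}, \cite{Zimmer}).

\begin{lemma}\label{lemma-parallel}
Let $\Sp(V_0)$ act algebraically on a smooth real algebraic variety $N$. Let $T$ be a smooth section of the associated bundle, defined on an open subset of $U_1$. If this subset and $T$ are invariant under $\SL\times\Gamma$, then $\nabla^VT=0$.
\end{lemma}
\begin{proof}
The derivative vanishes along the orbits. Let $\lambda$ be its restriction to $\R^2\otimes V$. The pair $(T,\lambda)$ is an invariant section for the cocycle $(g,g_*)$, which has values in $\SL\times\Sp(V_0)$. Suppose that $\lambda\ne0$ on an ergodic component. By the cocycle reduction lemma \cite[5.2.11]{Zimmer}, on this component the cocycle is cohomologous to one with values in the stabiliser $S$ of a single value of $(T,\lambda)$.

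If the projection of $S$ to $\SL$ were contained in a proper algebraic subgroup $S'$, we would obtain an invariant probability measure on $\SL/S'$. This contradicts the Borel density theorem. So the Lie algebra $\mathfrak s$ of $S$ projects onto $\fsl$. Then $\mathfrak s\cap\fsl$ is an ideal of $\fsl$. It is proper since $\lambda\ne0$, so it is zero, and $\mathfrak s$ embeds into $\fsp(V_0)$.

We have found a measurable invariant subbundle of $\fsp(V)$ which maps equivariantly onto the adjoint representation of $\SL$. Hence $2$ is a Lyapunov exponent of $a_t$ on $\fsp(V)$. This is impossible at a generic point. Thus $\lambda=0$ almost everywhere, and so everywhere.
\end{proof}

\section{The Lie algebra $\fg$}\label{sec-lie}

\subsection{Construction}
By Lemma \ref{lemma-parallel}, the quartic $\Rq$ is $\nabla^V$-parallel on $U_1$. We now apply Cartan's construction of a Lie algebra from a parallel curvature tensor (for its relation to symmetric para-quaternionic spaces see \cite{DJS}). Let $\Rq_0$ be a quartic on $V_0$ representing $\Rq$, and $\fh\subset\fsp(V_0)$ its stabiliser. Set $\fm=\R^2\otimes V_0$, and
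$$
\fg=\fsl\oplus\fm\oplus\fh\ \subset\ \fsl\oplus\fm\oplus\fsp(V_0)=\fsp(\R^2\oplus V_0).
$$
Consider the bundle over $U_1$ of those symplectic frames $\R^2\oplus V_0\to W_\xi$ which take the basis of $\R^2$ to $(x,y)$, and $\Rq_0$ to $\Rq$. On this bundle the connection form $\varpi$ of $\nabla$ has values in $\fg$. It is a coframe, because $\nabla_u\omega=u$. By (\ref{eq-curv}) it satisfies $d\varpi+\frac12[\varpi,\varpi]=0$, where
\begin{equation}\label{eq-bracket}
[A,A']=AA'-A'A-R_0(A_\fm,A'_\fm).
\end{equation}
Here $R_0:\Lambda^2\fm\to\fsp(V_0)$ is the constant curvature term determined by $\Rq_0$. Therefore (\ref{eq-bracket}) is a Lie bracket on $\fg$. Note that it differs from the commutator only in the component $\fm\times\fm\to\fsp(V_0)$.

We obtain a bundle of Lie algebras $\mathfrak G\subset\fsp(W)=S^2W$, with the flat connection $D=d+\ad\varpi$. We extend it to $U$ by parallel transport along rays. On the sections with no $\fm$-component we have $D=\nabla$.

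\begin{lemma}\label{lemma-simple}
The following hold.
\begin{enumerate}
\item The Lie algebra $\fg_\C$ is simple.
\item The values of the curvature of $\nabla^V$ span $\fh$.
\item Every element of $\Sp(V_0)$ which normalises $\fh$ fixes $\Rq_0$.
\item The function $H$ is real analytic on $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
The three summands of $\fg_\C$ are the isotypic components for $\fsl$. So an ideal is the sum of its intersections with them. An ideal which meets $\fh$ meets $\fm$, and one which meets $\fm$ meets $\fsl$. Thus every non-zero ideal contains $\fsl$, which implies (1). The curvature of $\nabla^V$ is, up to sign, the $\fh$-component of the bracket on $\fm$. Since $\fm+[\fm,\fm]$ is an ideal, we get (2).

Let $\kappa$ be the Killing form. Its restriction to $\fsl\oplus\fh$ is computed from commutators alone. Consider the identity
\begin{equation}\label{eq-kill}
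\kappa([A,m],m')=\kappa(A,[m,m']),\qquad m,m'\in\fm .
\end{equation}
Taking $A\in\fsl$ shows that on $\fsl\oplus\fm$ the form $\kappa$ agrees with the Killing form of $\fsp(\R^2\oplus V_0)$. Taking $A\in\fh$ then shows that the $\fh$-component of $[m,m']$ is determined by the subalgebra $\fh$. So $\Rq_0$ is determined by $\fh$, which proves (3).

Finally, let $\mu=\omega^2\in S^2W_\C$. This is a section of the $\fsl$-summand of $\mathfrak G_\C$, and $D_u\mu=2\omega u$. So in a flat trivialisation $\mu$ is a holomorphic map to $\fg_\C$. Since $H^2$ is a constant multiple of $\kappa(\mu,\bar\mu)$, we get (4).
\end{proof}

\subsection{Compatibility with the Hodge structure}
The next proof is a version of the theorem of the fixed part (compare \cite{Filip}).

\begin{lemma}\label{lemma-J}
The complex structure $J$ is a section of the summand $\fsl\oplus\fh$ of $\mathfrak G$.
\end{lemma}
\begin{proof}
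We need to show that $J$ fixes $\Rq$, and we may assume $\Rq\ne0$. Let $\psi=\log\|\Rq\|$, where we use the Hodge norm. Along a disc, $\psi$ is the composition of the period curve, which is a harmonic map, with a convex function on the Siegel space. Indeed, for a symmetric $A\in\fsp(V)$ the function $t\mapsto\log\|e^{tA}\Rq\|$ is convex, and its second derivative vanishes only if $\Rq$ is an eigenvector of $A$.

Thus $(Z^2+(iZ)^2)\psi\ge0$ on $U_1$. By the Cauchy estimates, the first two derivatives of $\psi$ along the discs are bounded. The flows of $Z$ and $iZ$ preserve a finite measure on $U_1/\Gamma$. So the integral of $(Z^2+(iZ)^2)\psi$ is zero, and this function vanishes.

Along a disc write $\nabla=\nabla'+N\,d\zeta+\bar N\,d\bar\zeta$, where $\nabla'$ preserves $J$, and $N$ maps $V^{1,0}$ to its conjugate. We have shown that $\Rq$ is an eigenvector of $N+\bar N$ and of $i(N-\bar N)$. Since $N$ and $\bar N$ are nilpotent, they kill $\Rq$. Hence they kill each Hodge component of $\Rq$, and these components are parallel along the orbits.

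So for every $t$ the quartic $e^{tJ}\Rq$ is invariant. It is parallel by Lemma \ref{lemma-parallel}, and it is fixed by $\fh$ by Lemma \ref{lemma-simple}(2). This means that $e^{tJ}$ normalises $\fh$. We conclude by Lemma \ref{lemma-simple}(3).
\end{proof}

In particular, $\nabla_uJ=D_uJ$ belongs to $\mathfrak G$. Up to a constant, its two Hodge components are $\beta(u;\cdot,\cdot)$ and the conjugate form.

\begin{theorem}\label{thm-curved}
If $\Rq\not\equiv0$ then $\Yc\equiv0$.
\end{theorem}
\begin{proof}
Extend $\Yc$ to $V_\C$ by letting it vanish when one argument lies in $\overline{V^{1,0}}$. By the previous remark, $\Yc(u,\cdot,\cdot)\in\fh_\C$ for all $u\in V_\C$.

The diagonal subalgebra of $\fsl$ defines a contact grading $\fg_\C=\fg_{-2}\oplus\dots\oplus\fg_2$, where $\fg_{-1}=V_\C$ and $\fg_0=\C\oplus\fh_\C$. Let $\fg_-=\fg_{-2}\oplus\fg_{-1}$. Define $\delta:\fg_-\to\fg_\C$ by $\delta(u)=\Yc(u,\cdot,\cdot)$ on $\fg_{-1}$, and $\delta=0$ on $\fg_{-2}$. Since $\Yc$ is symmetric, $\delta$ is a derivation of degree one.

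By a theorem of Yamaguchi \cite[Section 5]{Yamaguchi}, a contact graded complex simple Lie algebra is the Tanaka prolongation of the pair $(\fg_-,\fg_0)$, unless it is a symplectic algebra. In the symplectic case $\fh=\fsp(V_0)$, which forces $\Rq_0=0$. So $\delta=\ad A$ for some $A\in\fg_1$. But a non-zero element of $\fg_1$ does not commute with $\fg_{-2}$. Thus $\delta=0$.
\end{proof}

\section{Proof of Theorem \ref{thm-dich}}\label{sec-ball}

\subsection{Analytic continuation of the cometric}
The following lemma is used in the proofs of both main theorems.

\begin{lemma}\label{lemma-cont}
Let $M$ be a connected complex manifold of dimension $2n$, let $j:M\to T^*X$ be holomorphic, and let $\wh H:M\to\R$ be real analytic. Let $M^\sharp$ be the set of points $m\in j^{-1}(U)$ near which $j$ is biholomorphic and $\wh H=H\circ j$. If $M^\sharp$ is not empty, then it is dense in $M$.
\end{lemma}
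\begin{proof}
After removing a proper analytic subset, which leaves $M$ connected, we may assume that $j$ is locally biholomorphic and avoids the zero section. Define $\sigma$ on $M$ from $j^*\alpha$ and $\wh H$. The identities of Lemma \ref{lemma-sigma} hold on the open set $M^\sharp$, hence on $M$. So $W$, $\nabla$ and $\omega$ extend analytically to $M$. The bundle $V$ extends to a neighbourhood of the closure $K$ of $M^\sharp$, because $\wh H=H\circ j>0$ on $K$.

Let $\gamma:[0,1]\to M$ be either an integral curve of one of the fields $A\omega$, or a geodesic whose initial velocity lies in $V$ or in $iV$. Suppose that $\gamma(0)\in M^\sharp$, and that $j(\gamma(0))$ satisfies the conclusion of Lemma \ref{lemma-complete}. Then the curve in $U$ with the same initial data is defined on $[0,1]$. Both curves are analytic, so this curve is $j\circ\gamma$. By Lemma \ref{lemma-simple}(4), the germs of $\wh H$ and $H\circ j$ agree along $\gamma$. Thus $\gamma$ lies in $M^\sharp$.

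Such initial points are dense in $K$. So by continuity every curve of this kind which starts in $K$ stays in $K$. The initial velocities of these curves span $TM$. Following $4n$ of them in succession, for short times, we fill a neighbourhood of any given point of $K$. Hence $K$ is open, and $K=M$.
\end{proof}

\subsection{The period map}
We recall two facts about an irreducible bounded symmetric domain $\mathcal D$ (see \cite{Loos}, \cite{F-K}). We identify its cotangent space at a point with the summand $\fp^+$ of $\fg_\C=\fp^+\oplus\mathfrak k_\C\oplus\fp^-$. A non-zero $\eta\in\fp^+$ has \textsl{rank one} if $(\ad\eta)^2\fp^-=\C\eta$.
\begin{itemize}
\item[(a)] The elements of rank one form a single orbit $\mathcal V$ of the complexified isotropy group. This orbit spans $\fp^+$, and $\mathbb P\mathcal V$ is a connected smooth projective variety. If $\mathbb P\mathcal V=\mathbb P\fp^+$ then $\mathcal D$ is the ball.
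\item[(b)] For every tangent vector $z\ne0$, the set on which $\Real\eta(z)$ attains its maximum over the unit elements $\eta\in\mathcal V$ is connected. (By the spectral theorem, it is the set of primitive idempotents of a simple Euclidean Jordan algebra.)
\end{itemize}

\begin{theorem}\label{thm-ball}
If $\Yc\equiv0$ then $X$ is biholomorphic to the ball.
\end{theorem}
\begin{proof}
Conjugation by $J$ is an involution $\vartheta$ of $\fg$, by Lemma \ref{lemma-J}. The form $-\kappa(A,\vartheta A)$ is positive on $\fm$, where $\kappa$ is the symplectic Killing form. It is positive on $\fsl\oplus\fh$, since there $-\ad\vartheta A$ is the adjoint of $\ad A$ for the Hodge inner product. So $\vartheta$ is a Cartan involution, and $J$ is central in its fixed subalgebra $\mathfrak k$. Hence the adjoint orbit $\mathcal D$ of $J$ is an irreducible bounded symmetric domain.

Trivialise $\mathfrak G$ near a point $\xi\in U_1$, and let $p=\pi(\xi)$. Then $J$ becomes a map to $\mathcal D$, whose derivative is given by $\beta$. So this map is holomorphic, and since $\Yc\equiv0$ it is constant along the fibres of $\pi$. We obtain a holomorphic map $P:O\to\mathcal D$, defined on a connected neighbourhood $O$ of $p$.

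The element $\mu=\omega^2$ belongs to $\fp^+=\fg_\C\cap S^2W^{1,0}$, and it has rank one. The tangent space of $\mathcal V$ at $\mu$ is $[\mathfrak k_\C,\mu]=\omega\cdot W^{1,0}$. Thus $\dim\mathcal V=n$. The pairing $\kappa(\mu,D_uJ)$ is a non-zero constant multiple of $\beta(u;\omega,\omega)=-2\alpha(u)$. Therefore, we can normalise the identification of $\fp^+$ with the cotangent space, and the invariant Hermitian norm on it, so that
$$
P^*\mu(\xi')=\xi',\qquad \|\mu(\xi')\|=H(\xi')
$$
for all $\xi'$ near $\xi$.

Let $M\to O$ be the pull back by $P$ of the bundle of rank one covectors. Let $j(\eta)=P^*\eta$ and $\wh H(\eta)=\|\eta\|$. Then $\mu$ is a local inverse of $j$, and Lemma \ref{lemma-cont} gives
\begin{equation}\label{eq-all}
H(P^*\eta)=\|\eta\|\qquad\text{for every }\eta\in M .
\end{equation}
In particular, over the point $p$ the linear projection $P^*:\mathbb P\mathcal V\to\mathbb PT^*_pX$ has no base points. So it is a finite map, whose degree is the degree of the variety $\mathbb P\mathcal V$.

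By (\ref{eq-all}), and since $\xi$ is regular, $j^{-1}(\xi)$ is the set from (b) for $z=dP(v_\xi)$. So it is connected. It contains the point $\mu(\xi)$, at which $j$ is locally biholomorphic. Hence the degree is one, and $\mathbb P\mathcal V$ is linear. By (a), $\mathcal D$ is the ball of dimension $n$. By (\ref{eq-all}), $P$ is a local isometry onto the ball with a multiple of its Kobayashi metric.

It remains to extend the inverse of $P$. Assume that $P(p)=0$. By Lemma \ref{lemma-cont}, $U$ meets $T^*O$ in a dense set. So by tautness every unit vector at $p$ is tangent to a holo-isometric disc. Near $p$ such a disc is totally geodesic, so $P$ takes it to a linear disc $\zeta\mapsto\zeta v$, with $|v|=1$. Therefore the germ $P^{-1}$ extends holomorphically to every linear disc in the ball. By tautness the extension $\Phi:\mathcal D\to X$ is continuous, and by Hartogs' theorem it is holomorphic. It preserves the distance from the centre. So it is proper, and $\Phi^{-1}(p)=\{0\}$. Since $\Phi$ is unramified at $0$ it has degree one, and it is biholomorphic.
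\end{proof}

\subsection{Proof of Theorem \ref{thm-dich}}
Suppose that $X$ is not the ball. By Theorem \ref{thm-curved} and Theorem \ref{thm-ball}, we have $\Rq\equiv0$ on every component of the set from Proposition \ref{prop-U}. So $W$ is a flat symplectic bundle. Since $\nabla_u\omega=u$, in a flat symplectic frame the section $\omega$ is a holomorphic chart. By (\ref{eq-omega}) and (\ref{eq-dg}), these charts are period coordinates. \qed

\section{Lyapunov exponents}\label{sec-lyap}

In this section and the next we assume $\Rq\equiv0$, so that $\fh=\fsp(V_0)$. For generic $\xi$, let $E_\xi\subset V_\xi$ be the space of vectors whose Hodge norm decays exponentially under $a_t$, as $t\to+\infty$. It is isotropic, and all Lyapunov exponents on $E^\perp/E$ are zero. Since the vertical rays in $\Ha$ are asymptotic to each other, $E$ is invariant under $\Aff$.

\begin{proposition}\label{prop-lyap}
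For almost every $\xi\in U_1$ the subspace $E_\xi$ is Lagrangian in $V_\xi$.
\end{proposition}

\begin{claim}\label{claim-span}
For almost every $\xi$, the period curve is not contained in a hyperplane section of the Lagrangian Grassmannian of $V_\C$.
\end{claim}
\begin{proof}
Consider the linear forms on this Grassmannian which vanish on the period curve. They are defined by linear equations which depend analytically on $\xi$. So over an open invariant set of full measure they form a smooth invariant subbundle. By Lemma \ref{lemma-parallel} and Lemma \ref{lemma-simple}(2), its fibres are preserved by $\fsp(V)$. The space of all linear forms is an irreducible representation, so the subbundle is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-lyap}]
We use the argument behind the Kontsevich--Forni formula \cite{Forni}. Along a disc, the image of $V^{1,0}\cap E^\perp_\C$ in $(E^\perp/E)_\C$ is a holomorphic family of positive Lagrangian subspaces. Its Hodge norm is the norm induced from $V$, as one sees by identifying $E^\perp/E$ with $(E\oplus JE)^\perp$. Let $\tau(w)$, $w\in\Ha$, be its period matrix, in a basis in which $\tau(i)=i\operatorname{Id}$. Set
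$$
\psi(w)=-\log\det\Img\tau(w).
$$
The hyperbolic Laplacian of $\psi$ is $\Lambda(m_w\xi)$, where $\Lambda\ge0$ is a constant multiple of the energy density of $\tau$. This is a bounded function on $U_1/\Gamma$. Average $\psi$ over the circle of radius $r$ about $i$, and integrate over $\xi$. Since $m_w$ preserves the measure, Green's formula shows that the result is comparable to $r\int\Lambda$ for large $r$.

On the other hand, $|\psi(w)|$ is at most a constant times the distance from $\tau(i)$ to $\tau(w)$, which is $O(r)$. Let $w$ move along a ray from $i$ other than the upward one. Then $\Real w$ stays bounded. So, up to a bounded error, this distance is the distance from $\tau(w)$ to $\tau(\Real w+i)$. The latter is comparable to the logarithm of the norm of $(a_t)_*$ on $E^\perp/E$ at the point $m_w\xi$, where $e^{-2t}=\Img w$. The exponents on $E^\perp/E$ vanish, so its integral over $\xi$ is $o(r)$. By dominated convergence, $\int\Lambda=0$.

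Thus $\tau$ is constant for almost every $\xi$. Its value defines a Lagrangian subspace of $V_\C$ containing $E_\C$. If $E\ne E^\perp$, then every point of the period curve meets this subspace non-trivially. This condition defines a hyperplane section, and we conclude by Claim \ref{claim-span}.
\end{proof}

We set $L_\xi=E_\xi\oplus\R y$. This is the Lagrangian subspace of all vectors in $W_\xi$ which decay exponentially. We extend this notation, and the word generic, to $U$ by scaling.

\begin{lemma}\label{lemma-L}
If $(x,y)$ and $(x',y)$ are generic points of a small convex period chart, then they have the same subspace $L$.
\end{lemma}
\begin{proof}
After scaling, and moving one point along $a_t$, we may assume that both lie in $U_1$. Then $x'-x\in V\oplus\R y$. By (\ref{eq-contract}), at the recurrence times of $(x,y)$ the segment between the two points shrinks to a point, modulo $\Gamma$. At these times the two Hodge norms of a parallel vector are comparable. So the vector has the same exponent at both points.
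\end{proof}

\section{Equivariant retractions}\label{sec-ret}

We now assume in addition that every disc $\phi_\xi$, $\xi\in U_1$, is a holomorphic retract. Let $\mathcal R$ be the space of pairs $(\xi,F)$, where $\xi\in U_1$, and $F:X\to\Ha$ is a holomorphic function with $F(\pi(\xi_w))=w$. The group $\Aff$ acts on it by
$$
m_w(\xi,F)=\Big(m_w\xi,\ \frac{F-\Real w}{\Img w}\Big).
$$
By Montel's theorem, the surjection $\mathcal R/\Gamma\to U_1/\Gamma$ is proper. Since $\Aff$ is amenable, the Liouville measure lifts to a finite $\Aff$-invariant measure $\nu$ on $\mathcal R/\Gamma$.

For small $e\in V_\xi$, let $\xi+e\in U_1$ be the point with period coordinates $(x+e,y)$.

\begin{lemma}\label{lemma-fast}
For $\nu$-almost every $(\xi,F)$, and for all small $e\in E_\xi$, the differential of $F$ at the point $\pi((\xi+e)_w)$ is $2(\xi+e)_w$.
\end{lemma}
\begin{proof}
Let $G_e(w)=F(\pi((\xi+e)_w))$, and $u(e,w)=\Img G_e(w)-\Img w$. By (\ref{eq-contract}) and recurrence, $G_e(iY)/(iY)\to1$ along a sequence $Y\to\infty$. So by Julia's lemma $u(e,\cdot)$ is a non-negative harmonic function on $\Ha$. It is real analytic in $e$ near $e=0$, where it vanishes. We claim that $u=0$ for small $e\in E$.

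Otherwise, let $Q(e,w)$ be the first non-zero homogeneous term in the expansion of $u$ in $e\in E$, and let $k$ be its degree. Then $Q\ge0$, so $k\ge2$. Also $Q$ is harmonic in $w$, so
$$
\rho(\xi,F)=\max_{\|e\|=1}Q(e,i)>0 .
$$
The map $m_w$ takes $\xi+e$ to $m_w\xi+e/\sqrt{\Img w}$. Therefore $k$ is invariant under $\Aff$, and
$$
\rho(m_w(\xi,F))=(\Img w)^{k/2-1}\max_{\|e\|_w=1}Q(e,w),
$$
where $\|\cdot\|_w$ is the Hodge norm at $\xi_w$.

Let $q(w)$ be the average of $Q(e,w)$ over the sphere $\|e\|_i=1$. This is a positive harmonic function. Since $Q(\cdot,w)$ is a non-negative polynomial of degree $k$, we have $Q(e,w)\le c\,q(w)\|e\|_i^k$, where $c$ depends only on $k$ and $n$. So for $\Img w\le1$
\begin{equation}\label{eq-rho}
\rho(m_w(\xi,F))\le c\,q(w)\,\epsilon(w)^k,\qquad \epsilon(w)=\max_{0\ne e\in E}\frac{\|e\|_i}{\|e\|_w}.
\end{equation}

Suppose that the set of pairs with a given degree $k$ has positive measure. Choose a random pair from this set. Let $w=s+iY$, where $s\in[0,1]$ is uniformly distributed, and let $Y\to0$. The integral $\int_0^1q(s+iY)\,ds$ is at most a constant times $q(i)$. So $q(w)$ is bounded in probability. The number $\epsilon(w)$ is at most a constant times the norm of $(a_t)_*$ on $E$ at the point $m_w\xi$, where $e^{-2t}=Y$. Since $m_w$ preserves the measure, $\epsilon(w)\to0$ in probability. So by (\ref{eq-rho}), $\rho\circ m_w\to0$ in probability. But $\rho\circ m_w$ has the same distribution as $\rho>0$. This contradiction proves the claim.

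Thus $G_e$ is a translation of $\Ha$. Both $\frac12dF$ and $(\xi+e)_w$ have norm at most $\Img w$, and both take the value $\frac12$ on the derivative of $w\mapsto\pi((\xi+e)_w)$. They are equal because the second one is regular.
\end{proof}

\subsection{The generating function}
Call $\xi\in U$ \textsl{good} if its unit multiple is generic, $E_\xi$ is Lagrangian, and some retraction $F$ satisfies the conclusion of Lemma \ref{lemma-fast}. Almost every covector is good. By Fubini's theorem, almost every $\xi=(x,y)\in U_1$ has in addition the property that $(x',y)$ is good for almost every $x'$ near $x$. Fix such a $\xi$, and let $p=\pi(\xi)$ and $L=L_\xi$.

Choose a Lagrangian complement $L'$ of $L$ which contains $x$. Identify $L'$ with $\R^n$, and $L$ with its dual. Write $\omega=(b,\hat b)\in L'_\C\oplus L_\C$, and let $b_0\in\R^n$ be the value of $b$ at $\xi$. The form $h$ vanishes on $L_\C$, so $L_\C$ is transverse to $W^{1,0}$. Hence $z=\pi(\xi')$ and $b$ are holomorphic coordinates of a covector $\xi'$ near $\xi$.

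Let $f(z,b)=\frac12\,b\cdot\hat b$. (For fixed $z$ this is a prepotential in the sense of special K\"ahler geometry \cite{Freed}.) From (\ref{eq-omega}) we get $df=\alpha+\hat b\cdot db$. Therefore $f$ is homogeneous of degree two in $b$, and
\begin{equation}\label{eq-f}
\xi'=d_zf,\qquad \hat b=\pt_bf,\qquad H(d_zf)=\Img(\bar b\cdot\pt_bf).
\end{equation}
The subspace $W^{1,0}$ is the graph of $\pt_b^2f$. So the Levi form of $H$ along the fibre is $\Img\pt_b^2f$, and $\Yc$ vanishes exactly where $\pt_b^3f$ does.

\begin{lemma}\label{lemma-tau}
The germ $\tau(z)=\pt^2_bf(z,b_0)$ extends to a holomorphic map from $X$ to the Siegel upper half space.
\end{lemma}
\begin{proof}
The covectors $(\xi+e)_w$, $e\in E$, have the coordinates $b=b_0$ and $\hat b=e+wy$. They form a set of uniqueness for holomorphic functions on $\{b=b_0\}$. So by Lemma \ref{lemma-fast} we have $2f(\cdot,b_0)=F$ near $p$.

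By Lemma \ref{lemma-L}, the same argument applies to every good point $(x',y)$ near $\xi$, with the same coordinates. It shows that for the corresponding real $b$ the germ $f(\cdot,b)$ is a positive multiple of a retraction, plus a real constant. Thus for a dense set of real $b$ near $b_0$, the germ $f(\cdot,b)$ extends to a holomorphic map $X\to\Ha$. By Montel's theorem this holds for all real $b$ near $b_0$, and the extension is continuous in $b$. By the analytic case of Lemma \ref{lemma-prop}, $f$ extends holomorphically to a connected neighbourhood $M$ of $X\times\{b_0\}$ in $X\times\C^n$.

Apply Lemma \ref{lemma-cont} with $j=d_zf$ and $\wh H=\Img(\bar b\cdot\pt_bf)$. By (\ref{eq-f}) the set $M^\sharp$ is not empty, so it is dense. On this set $\Img\pt_b^2f$ is the Levi form of $H$ along the fibre at a regular covector, so it is positive. Hence $\Img\tau\ge0$ on $X$. Since $\Img\tau(p)>0$, the maximum principle gives $\Img\tau>0$.
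\end{proof}

\subsection{The Schwarz lemma to third order}

\begin{theorem}\label{thm-flat}
Suppose that $\Rq\equiv0$, and that every disc $\phi_\xi$, $\xi\in U_1$, is a holomorphic retract. Then $\Yc\equiv0$.
\end{theorem}
\begin{proof}
We keep the above notation. For $b\in\C^n$ let $\eta(b)=\frac12\,b^{t}(d\tau)_p\,b\in T_p^*X$. The Schwarz lemma for the map $\tau$ from Lemma \ref{lemma-tau} gives
\begin{equation}\label{eq-schwarz}
H(\eta(b))\le\bar b^{\,t}\Img\tau(p)\,b .
\end{equation}
Write $b=b_0+s$, and $f=\frac12b^t\tau(z)b+r(z,b)$. Since $f$ is homogeneous of degree two, we have $r=G(z,s)+O(|s|^4)$, where $G$ is a cubic form in $s$. We also have $b\cdot\pt_br=2r$, and $\bar b=b+\bar s-s$. So (\ref{eq-f}) yields, at the point $p$,
$$
H(d_zf)=\bar b^{\,t}\Img\tau(p)\,b+\Img\big(\bar s\cdot\pt_sG-G\big)+O(|s|^4).
$$
On the other hand $d_zf=\eta(b)+d_zG+O(|s|^4)$. Since $H$ is smooth near $\xi=\eta(b_0)$, we get
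$$
H(\eta(b))=H(d_zf)-\Real\big(d_zG(v_\xi)\big)+O(|s|^4).
$$
Substituting these two expansions into (\ref{eq-schwarz}), we obtain
$$
\Img\big(\bar s\cdot\pt_sG-G\big)-\Real\big(d_zG(v_\xi)\big)\le O(|s|^4).
$$
The left hand side is a real cubic form in $s$, so it vanishes identically. Its part of bidegree $(2,1)$ is $\frac1{2i}\,\bar s\cdot\pt_sG$. Hence $G(p,\cdot)=0$, which means that $\Yc=0$ at $\xi$. This holds for almost every $\xi\in U_1$, and the theorem follows by continuity and scaling.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}

Suppose that $X$ is not the ball. The set of regular covectors with $\|v_\xi\|_C<1$ is open. If it is not dense in the set of regular covectors, let $U_0$ be the non-empty interior of its complement in that set.

Let $\xi\in U_0$. By tautness and Montel's theorem there are holomorphic maps $\phi:\D\to X$ and $F:X\to\D$ with $\phi'(0)=v_\xi$, $F(\phi(0))=0$, and $dF(v_\xi)=1$. By the Schwarz lemma, $F\circ\phi$ is the identity. So $\phi$ is a holo-isometric disc and a holomorphic retract. We can therefore construct the set $U$ from Proposition \ref{prop-U}, and all of its discs are retracts.

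If $\Rq\not\equiv0$ then $\Yc\equiv0$ by Theorem \ref{thm-curved}. If $\Rq\equiv0$ then $\Yc\equiv0$ by Theorem \ref{thm-flat}. In both cases Theorem \ref{thm-ball} shows that $X$ is the ball, which is a contradiction. This proves the second statement of the theorem.

Finally, choose a regular $\xi$ with $\|v_\xi\|_C<1$, and a smooth curve $z(t)$ with $z'(0)=v_\xi$. Since $H$ is continuous, $\dist_K(z(0),z(t))=t+o(t)$ as $t\to0^+$. On the other hand, $\dist_C(z(0),z(t))=t\|v_\xi\|_C+o(t)$. Thus $\dist_C\ne\dist_K$. \qed

\end{document}
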